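\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algo}{Algorithm}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vbl}{\mathsf{vbl}}
\newcommand{\lab}{\mathsf{lab}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\Split}{\textnormal{\textsf{Split}}}
\newcommand{\Replay}{\textnormal{\textsf{Replay}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}

\title{Distributed Lov\'asz local lemma up to Shearer's bound\\ in $\poly(\log\log n)$ rounds}
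\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a sublogarithmic distributed algorithm for the Lov\'asz local lemma under its \emph{original} condition. Consider $n$ constraints, each violated with probability at most $p$ and each sharing variables with at most $\Delta$ constraints, itself included. For every fixed $\Delta$, the algorithm finds a satisfying assignment with high probability in $\poly(\log\log n)$ rounds of the LOCAL model, provided that
\[
\e\cdot p\cdot\Delta\le 1 .
\]
It also works throughout Shearer's region, with any fixed slack. Earlier sublogarithmic algorithms required a polynomially stronger condition such as $p\Delta^{8}\lesssim1$, and under the original condition the best known bound was $O(\log n)$. As consequences we obtain, under the original condition, a local computation algorithm with $O(\log n)$ probes, and measurable and Baire-measurable versions of the local lemma.

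The algorithm uses a device resembling one in the marginal sampler of He, Wang and Yin: a distribution is split into a part that can be drawn at once and a small overflow that is postponed. We apply this splitting to the resampling table of Moser and Tardos.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A constraint satisfaction problem (CSP) $\Phi=(V,\cC)$ consists of a set $V$ of independent random variables with finite domains and a set $\cC$ of at most $n$ constraints. Each $c\in\cC$ is a Boolean function of a subset $\vbl(c)\subseteq V$. An assignment is \emph{satisfying} if it makes all constraints true. The following data describe $\Phi$:
\begin{itemize}
\item the \emph{dependency graph} $G$ on $\cC$, in which distinct constraints are adjacent if they share a variable; $N[c]$ denotes the closed neighbourhood of $c$;
\item the \emph{constraint degree} $\Delta\ge2$, an upper bound on every $|N[c]|$;
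\item the \emph{violation probabilities} $p_c=\PP[\neg c]$ and their maximum $p$.
\end{itemize}
The \emph{Lov\'asz local lemma} (LLL) \cite{EL75} guarantees a satisfying assignment when
\begin{equation}\label{eq:lll}
\e p\Delta\le1 .
\end{equation}
The constant $\e$ is asymptotically optimal, even for $k$-SAT \cite{GST16}. Shearer \cite{She85} found the exact condition for abstract events with a given dependency graph. For $S\subseteq\cC$ put $Z_S(q)=\sum_I(-1)^{|I|}\prod_{c\in I}q_c$, where $I$ runs over the independent subsets of $S$. \emph{Shearer's region} is the set of vectors $q\ge0$ with $Z_S(q)>0$ for all $S$.

\begin{condition}[slack $\eps$]\label{cond:slack}
The vector $((1+\eps)p_c)_{c\in\cC}$ lies in Shearer's region, where $0<\eps\le1$.
\end{condition}

Condition \eqref{eq:lll} implies Condition~\ref{cond:slack} with an $\eps$ that depends only on $\Delta$ (Section~\ref{sec:prelim}).

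\medskip\noindent\textbf{The distributed LLL.}
In the LOCAL model \cite{Lin92}, every constraint is a processor with a unique identifier of $O(\log n)$ bits. It knows $n$, its own constraint and the laws of its variables. In each round it exchanges messages of any size with its neighbours in $G$. We consider bounded degree, that is, constant $\Delta$. In this setting the LLL has a special role. Chang and Pettie \cite{CP19} showed that every locally checkable problem with a randomized $o(\log n)$-round algorithm reduces to an LLL instance with a \emph{polynomial} condition $p\Delta^b\le1$, for $b$ as large as one likes.

Under \eqref{eq:lll}, the algorithm of Moser and Tardos \cite{MT10} and its refinements \cite{CPS17,Gha16} take $O(\log n)$ rounds. The known lower bound is $\Omega(\log\log n)$ \cite{B+16}. Fischer and Ghaffari \cite{FG17} gave the first algorithm with $2^{O(\sqrt{\log\log n})}$ rounds, assuming $p\Delta^{32}\lesssim1$. Ghaffari, Harris and Kuhn \cite{GHK18} lowered the exponent to $8$, and the network decomposition of Rozho\v{n} and Ghaffari \cite{RG20} brought the time down to $\poly(\log\log n)$. Later work improved the dependence on $\Delta$ \cite{Dav23} and the node-averaged complexity \cite{Dav25}, again under polynomial conditions.

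The same gap appears in two other areas. For local computation algorithms, $O(\log n)$ probes suffice under a polynomial condition \cite{BGR21}, whereas the bound for the general LLL in \cite{AGI20} is a power of $n$. In descriptive combinatorics, Bernshteyn \cite{Ber23} proved that Borel CSPs have measurable and Baire-measurable solutions when $p\Delta^8\le2^{-15}$. Under the original condition, such results were known for approximate solutions and for Bernoulli shifts \cite{Ber19}, and for graphs of subexponential growth \cite{CGMPT16}. See \cite{BW25} for further results under polynomial conditions.

\medskip\noindent\textbf{Challenges for the original condition.}
The sublogarithmic algorithms above go back to Beck \cite{Bec91} and Alon \cite{Alo91}. They assign variables at random, and freeze a constraint once its conditional violation probability reaches a threshold $\alpha$. For the remaining instance to be solvable one needs $\alpha\Delta\lesssim1$. For it to break into small components, $p/\alpha$ must be below a negative power of $\Delta$. The two requirements cannot both hold when $p\Delta$ is a constant.

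Resampling has no such loss. However, $r$ rounds of it leave a constraint violated with probability $\e^{-\Theta(r)}$, while the outcome depends on $\Delta^{\Theta(r)}$ constraints. This is too weak for the reduction of Chang and Pettie.

To the best of our knowledge, it has therefore remained open whether $o(\log n)$ rounds suffice under \eqref{eq:lll}, and whether the measurable LLL holds under \eqref{eq:lll}.

\subsection{Our results}
We answer both questions in the affirmative.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ with the following property. For every $\Delta$ and $\eps$, a randomized LOCAL algorithm solves every CSP of constraint degree at most $\Delta$ that satisfies Condition~\ref{cond:slack}, in $O_{\Delta,\eps}((\log\log n)^{c_0})$ rounds and with probability at least $1-n^{-2}$. In particular, this applies whenever $\e p\Delta\le1$.
\end{theorem}

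The bound does not depend on the domain sizes or on the number of variables in a constraint. It matches the lower bound of \cite{B+16} up to the exponent $c_0$. The hidden constant is very large, and we claim nothing for growing $\Delta$.

\begin{example}
For every fixed $k$, a $k$-CNF formula in which each clause shares variables with at most $2^k/\e$ clauses is solved in $\poly(\log\log n)$ rounds. The condition of \cite{GHK18} allows about $2^{k/8}$ clauses.
\end{example}

\subsubsection{Reduction to a polynomial condition}
On graphs of bounded degree, the original condition turns out to be no harder than any polynomial one.

\begin{theorem}\label{thm:reduction}
For all $\Delta,\eps,b$ there is an $r$ with the following property. To every CSP $\Phi$ as in Theorem~\ref{thm:main} one can associate a CSP $\Phi'$ with the same number of constraints, constraint degree at most $\Delta'=\Delta^{2r}$, and violation probability $p'$ satisfying $p'(\Delta')^b\le1$. Both the construction of $\Phi'$ and the conversion of any solution of $\Phi'$ into a solution of $\Phi$ take $O(r)$ rounds.
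\end{theorem}

Chang and Pettie conjectured that $O(\log\log n)$ rounds suffice under some polynomial condition. By Theorem~\ref{thm:reduction}, their conjecture is equivalent to the same statement under \eqref{eq:lll}.

A \emph{local computation algorithm} answers queries for the values of single variables, consistently with one solution. It uses shared random bits and probes into the instance.

\begin{corollary}\label{cor:lca}
For fixed $\Delta$ and $\eps$, the CSPs of Theorem~\ref{thm:main} have a randomized local computation algorithm that makes $O(\log n)$ probes per query and succeeds with high probability.
\end{corollary}

This order is optimal, by the lower bound in \cite{BGR21}.

\subsubsection{Measurable local lemma}
A \emph{bounded Borel CSP} has a standard Borel space $V$ of variables, each uniform on the same finite set, and a Borel family of constraints. The number of variables in a constraint and the constraint degree are both bounded.

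\begin{theorem}\label{thm:measurable}
Suppose that a bounded Borel CSP satisfies $\e p\Delta\le1$, or more generally that all its finite subfamilies satisfy Condition~\ref{cond:slack} with the same $\eps$. Then it has a $\mu$-measurable solution for every Borel probability measure $\mu$ on $V$. It also has a Baire-measurable solution for every compatible Polish topology on $V$.
\end{theorem}

A Borel solution need not exist \cite{CJMST20}.

\subsection{Technique overview}
The Moser--Tardos algorithm reads its random values from a table. If the table contains no witness of size about $K$, then the algorithm stops after $K$ parallel sweeps \cite{MT10,CGH13,HH17}. We take $K$ to be a large constant and search for such a table. The witnesses through a given vertex have total probability $\e^{-\Omega(K)}$, and each involves only $O(K)$ vertices. Together they may cover $\Delta^{\Theta(K)}$ vertices, so a polynomial condition is out of reach. We work instead with the \emph{load} of a vertex, which is the total conditional probability of the bad events that involve it. Conditions of this kind also appear in the partial resampling framework of Harris and Srinivasan \cite{HS19}.

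Our main tool resembles a step in the sampling algorithm of He, Wang and Yin \cite{HWY22}, which builds on that of Anand and Jerrum \cite{AJ22}. They write the law of a variable as a mixture of a zone that can be drawn from immediately and a small \emph{overflow distribution}. If the draw misses the zone, then the variable is marked $\star$, and its overflow is resolved after the instance has fallen apart. Their sampler cannot be run here, because sampling is NP-hard once $p\Delta^2\gtrsim1$ \cite{BGGGS19} (see \cite{LWYZZ26} for recent progress on sampling). We use a similar splitting and borrow their terminology, but we do not need their recursion or Bernoulli factories.

We apply the splitting to the column of the table held by a vertex $u$. The zone consists of values that keep the load of $u$ below a threshold $\alpha$, and the overflow has load exactly $\alpha$. This has three effects. All conditional probabilities are martingales. Every load moves by at most $\alpha$ in each step. A $\star$ postpones one vertex only, rather than a ball of $\Delta^{\Theta(K)}$ vertices. Because of the small steps, a load reaches a dangerous level only with probability $\e^{-K^2}$. In that case we can afford to freeze a whole ball, as in \cite{Bec91,JPV21}.

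It remains to show that the postponed part shatters. There are two kinds of bad objects. A $\star$ is explained by a thin witness and is moderately rare. A frozen ball is large but extremely rare. He, Wang and Yin handle two kinds of bad events of different densities with their generalized $\{2,3\}$-tree, and our witness tree plays a similar role. The new difficulty is that witnesses overlap, and that their probability $\e^{-\Omega(K)}$ cannot pay for a jump of length $K$ in $G$. We cut the witnesses along thin layers into disjoint pieces, each of which pays for its own length.

\section{Notations for Heaps and Tables}\label{sec:notation}

We call the constraints \emph{vertices} when we use the geometry of $G$. For $S\subseteq\cC$, let $B_r(S)$ be the set of vertices within distance $r$ of $S$. Then $|B_r(v)|\le\Delta^r$. We assume that every variable occurs in some constraint. It is \emph{owned} by the constraint with the smallest identifier among those that contain it.

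\begin{definition}[heap and pyramid]
A \emph{heap} is a word over $\cC$, taken up to swapping consecutive letters that are distinct and non-adjacent in $G$. Its positions are called \emph{nodes}, and its letters \emph{labels}. The nodes carry the partial order generated by placing an earlier node below a later one whenever their labels are equal or adjacent. A \emph{pyramid} is a heap with a unique maximal node, its \emph{top}.
\end{definition}

For a heap $h$, let $|h|$ be its number of nodes and $\lab(h)$ its set of labels. The label set of a pyramid is connected in $G$. For a vector $q$, let $q(h)$ be the product of $q_c$ over the nodes of $h$, where $c$ is the label of the node. In particular, $p(h)$ is the product of the violation probabilities. Pyramids are the single-sink witness DAGs of \cite{HH17}.

\begin{definition}[table]
A \emph{table} $\omega$ of height $H$ has an entry $\omega(x,i)$ in the domain of $x$ for every $x\in V$ and $0\le i\le H$. The \emph{column} $\omega_v$ consists of the entries of all variables owned by $v$. Under $\PP$, the entries are independent and $\omega(x,i)$ has the law of $x$.

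In a heap with at most $H$ nodes, a node with label $c$ \emph{reads}, for each $x\in\vbl(c)$, the entry $\omega(x,i)$, where $i$ is the number of nodes below it whose labels contain $x$. The node is \emph{violated} if these values violate $c$. A heap \emph{occurs} in $\omega$ if all its nodes are violated.
\end{definition}

Distinct nodes read distinct entries, so $h$ occurs with probability $p(h)$. A node with label $c$ reads only columns of vertices in $N[c]$.

A \emph{state} is a probability measure $\pi=\bigotimes_v\pi_v$ on tables under which the columns are independent.

\section{The Distributed Algorithm}\label{sec:algorithm}

Let $t$ be an integer that is sufficiently large in terms of $\Delta$ and $\eps$. Fix the parameters
\begin{equation}\label{eq:param}
\begin{gathered}
K=t^6,\qquad \rho=t^5,\qquad J=t^4,\qquad R=2\Delta K,\qquad m=2\Delta t,\\
k=m\Delta^{\rho+1},\qquad \theta=\frac1{16k},\qquad \alpha=\frac{\theta}{8kK^2},\qquad \eta=\ln(1+\eps/2).
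\end{gathered}
\end{equation}
In estimates in terms of $t$, the implied constants depend only on $\Delta$ and $\eps$. For example, $1/\alpha=\e^{O(t^5)}$. Once $t$ is fixed, all these parameters are constants. Tables have height $\Delta K$ unless stated otherwise.

\subsection{Bad events and loads}
A pyramid $\gamma$ is \emph{long} if $K\le|\gamma|\le\Delta K$. We want a table in which no long pyramid occurs. Many nearly identical pyramids may occur together, so we group them.

\begin{definition}[nets and loads]
A \emph{net} of a long pyramid $\gamma$ is a set $A\subseteq\lab(\gamma)$ with $|A|\le m$ and $\lab(\gamma)\subseteq B_\rho(A)$. If $A$ is a net of some long pyramid, let $T_A$ be the event that some long pyramid with net $A$ occurs, and let $D_A=B_{\rho+1}(A)$. The \emph{load} of a vertex $u$ in a state $\pi$ is
\[
W_u(\pi)=\sum_{A:\,u\in D_A}\pi(T_A).
\]
\end{definition}

Every long pyramid $\gamma$ has a net. Indeed, take a maximal subset $A\subseteq\lab(\gamma)$ with pairwise distances greater than $\rho$. Suppose that $|A|\ge2$. The balls of radius $\lfloor\rho/2\rfloor$ around its points are disjoint. Each contains at least $\rho/2$ labels, because $\lab(\gamma)$ is connected. Hence $|A|\le2\Delta K/\rho=m$.

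The event $T_A$ is determined by the columns in $D_A$. We have $|D_A|\le k$, and $D_A\subseteq B_R(u)$ for every $u\in D_A$. So $W_u(\pi)$ depends only on the $\pi_v$ with $v\in B_R(u)$, and the number of nets with $u\in D_A$ is at most
\[
N_1=(\Delta^R+1)^m=\e^{O(t^7)}.
\]

\subsection{The main algorithm}

\begin{algo}[main algorithm]\label{alg:main}\leavevmode
\begin{enumerate}
\item Colour the vertices with $O(1)$ colours so that distinct vertices within distance $2R$ have different colours. Set $\pi\gets\PP$.
\item Go through the vertices $u$ in order of colour. If $W_v(\pi)>\theta$ for some $v\in B_R(u)$, then skip $u$. Otherwise set $\pi_u\gets\Split(\pi,u)$.
\item Form the \emph{residual CSP}. Its variables are the columns, with laws $\pi_v$ restricted to their supports. It has a constraint ``not $T_A$'' on the columns in $D_A$ for every net $A$ with $\pi(T_A)>0$. Solve it with the deterministic algorithm of Lemma~\ref{lem:det}, which gives a table $\omega$.
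\item Return $\Replay(\omega,K)$.
\end{enumerate}
\end{algo}

The turn of $u$ in Step 2 reads only the $\pi_v$ with $v\in B_{2R}(u)$, and changes only $\pi_u$. Vertices of the same colour can therefore act simultaneously. In the analysis we process them one at a time, in a fixed order. Let $\pi^i$ be the state after $i$ turns, let $i(u)$ be the index of the turn of $u$, and let $\pi^\infty$ be the final state.

\subsection{Splitting off the overflow}

\begin{algo}[$\Split(\pi,u)$]\label{alg:split}\leavevmode
\begin{enumerate}
\item If $W_u(\pi)\ge\alpha$, then mark $u$ with $\star$ and return $\pi_u$.
\item For each value $\sigma$ of the column $\omega_u$, let $g(\sigma)$ be the load of $u$ after $\pi_u$ is replaced by the point mass at $\sigma$. Set
\[
Q=\{\sigma: g(\sigma)\le\alpha\},\qquad
\lambda=1-\frac{\sum_{\sigma\notin Q}\pi_u(\sigma)(g(\sigma)-\alpha)}{\sum_{\sigma\in Q}\pi_u(\sigma)(\alpha-g(\sigma))}.
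\]
\item Draw $\sigma\sim\pi_u$. If $\sigma\in Q$, then with probability $\lambda$ declare $u$ \emph{assigned} and return the point mass at $\sigma$.
\item If $u$ was not assigned, then mark it with $\star$ and return the overflow distribution
\[
\frac{\pi_u-\lambda\,\pi_u\mathbf 1_Q}{1-\lambda\,\pi_u(Q)} .
\]
\end{enumerate}
\end{algo}

\begin{proposition}\label{prop:split}
Let $\pi'$ be the state obtained from $\pi$ by the turn of $u$. Then:
\begin{enumerate}
\item $\EE[\pi'_u]=\pi_u$;
\item either the turn is one that leaves $\pi$ unchanged with certainty, or $W_u(\pi')\le\alpha$ for every outcome;
\item if $u$ is marked with $\star$, then $W_u(\pi')\ge\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
The claims are clear if $u$ is skipped or if $\Split$ returns in its first step. Otherwise the mean of $g$ under $\pi_u$ is $W_u(\pi)<\alpha$, so $\lambda$ is well defined and lies in $(0,1]$. The point masses contribute $\lambda\pi_u\mathbf 1_Q$ to $\EE[\pi_u']$, and the overflow contributes the rest of $\pi_u$. An assigned value has $g(\sigma)\le\alpha$. By the choice of $\lambda$, the mean of $g$ under the overflow is exactly $\alpha$. Since $W_u$ is affine in $\pi_u$, this mean equals $W_u(\pi')$.
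\end{proof}

By the first item, $\pi^i(E)$ is a martingale for every event $E$. If $E$ is determined by the columns in a set $S$, then $\pi^i(E)$ changes only at turns of vertices in $S$.

\subsection{Replaying the table}
The procedure $\Replay(\omega,L)$ is the Moser--Tardos algorithm run on a given table. Each variable $x$ starts with the value $\omega(x,0)$. To \emph{resample} a constraint is to move each of its variables to its next entry. A \emph{sweep} goes through the classes of a proper $O(1)$-colouring of $G$ and resamples every currently violated constraint in the class. The procedure performs $L$ sweeps and returns the current values.

\section{Preliminary on Lov\'asz Local Lemma}\label{sec:prelim}

Let $\mu_c(q)$ be the sum of $q(\gamma)$ over all pyramids whose top has label $c$. The following facts are standard.

\begin{theorem}[\cite{CF69,Vie86,She85,KS11}]\label{thm:heaps}
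As formal power series, $\mu_c(q)=q_cZ_{\cC\setminus N[c]}(q)/Z_\cC(q)$. If $q$ lies in Shearer's region, then this series converges at $q$ to the stated value, and every $q'$ with $0\le q'\le q$ also lies in the region. The region contains every $q\ge0$ for which some $x\in[0,1)^\cC$ satisfies
\[
q_c\le x_c\prod_{c'\in N[c]\setminus\{c\}}(1-x_{c'})\qquad\text{for all }c.
\]
\end{theorem}

Taking $x_c=1/\Delta$ shows that \eqref{eq:lll} implies Condition~\ref{cond:slack} with $\eps=\e(1-1/\Delta)^{\Delta-1}-1>0$.

\begin{lemma}\label{lem:pyramids}
Assume Condition~\ref{cond:slack}. For every vertex $z$,
\[
\sum_{\gamma:\ \text{top has label }z}p(\gamma)\,\e^{\eta|\gamma|}\le\frac3\eps
\qquad\text{and}\qquad
\sum_{\gamma:\ z\in\lab(\gamma)}\frac{p(\gamma)\,\e^{\eta|\gamma|}}{|\gamma|}\le\frac3\eps,
\]
where both sums are over pyramids.
\end{lemma}

\begin{proof}
Put $q_c=(1+\eps/2)p_c$, so that $q(\gamma)=p(\gamma)\e^{\eta|\gamma|}$. The first sum is $\mu_z(q)$, and we may assume that $p_z>0$. We have $Z_\cC=Z_{\cC\setminus\{z\}}-q_zZ_{\cC\setminus N[z]}$, and this remains positive when $q_z$ is raised to $(1+\eps)p_z$. Hence $Z_\cC(q)>(\eps/2)p_zZ_{\cC\setminus N[z]}(q)$. It follows that $\mu_z(q)\le(1+\eps/2)/(\eps/2)\le3/\eps$.

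The same identity gives $\mu_c=q_c\,\partial_c\log(1/Z_\cC)$ as formal power series. Summing over $c$ and comparing homogeneous parts yields $\log(1/Z_\cC)=\sum_\gamma q(\gamma)/|\gamma|$. Now apply $q_z\partial_z$. This shows that $\mu_z=\sum_\gamma n_z(\gamma)q(\gamma)/|\gamma|$, where $n_z(\gamma)$ is the number of nodes with label $z$. The second bound follows.
\end{proof}

The next lemma is the usual witness argument \cite{MT10,CGH13,HH17}.

\begin{lemma}\label{lem:replay}
Let $\omega$ be a table of height $\Delta L$ in which no pyramid with between $L$ and $\Delta L$ nodes occurs. Then $\Replay(\omega,L)$ returns a satisfying assignment.
\end{lemma}

\begin{proof}
List the resampled constraints in order, and view the list as a heap. The nodes at or below a given node form a pyramid that occurs in $\omega$. We claim that each such pyramid has fewer than $L$ nodes, so that the table is never exhausted.

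Consider the first node for which this fails, and let $c$ be its label. Its pyramid consists of the node itself and the pyramids of the latest earlier nodes with each label in $N[c]$. It therefore has at most $1+\Delta(L-1)\le\Delta L$ nodes, contrary to the assumption.

Now suppose that $c$ is resampled in sweep $j\ge2$. At its turn in sweep $j-1$, either it was resampled, or it was satisfied and a neighbour has been resampled since. By induction, the pyramid of a node created in sweep $j$ has at least $j$ nodes. Hence nothing is resampled in sweep $L$, and all constraints are satisfied.
\end{proof}

\section{Correctness of the Algorithm}\label{sec:correct}

From now on we assume Condition~\ref{cond:slack} and the parameters in \eqref{eq:param}. This section shows that the random choices in Step 2 never destroy solvability.

\begin{theorem}\label{thm:correct}
For every outcome of Step 2, the residual CSP has constraint degree at most $kN_1$ and satisfies Condition~\ref{cond:slack} with slack $1$. Given any solution of it, Step 4 returns a satisfying assignment of $\Phi$.
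\end{theorem}

The proof rests on the following invariant.

\begin{lemma}\label{lem:invariant}
For every vertex $v$ we have $W_v(\pi^0)\le\alpha$, and $W_v(\pi^i)\le2\theta$ for all $i$. If $W_v$ ever exceeds $\theta$, then it does not change afterwards.
\end{lemma}

\begin{proof}
If $v\in D_A$, then $A$ contains a vertex of $B_{\rho+1}(v)$. A long pyramid has at most $(\Delta K+1)^m$ nets. By Lemma~\ref{lem:pyramids},
\[
W_v(\pi^0)\le\Delta^{\rho+1}(\Delta K+1)^m\cdot\frac{3\Delta K}{\eps}\,\e^{-\eta K}=\e^{O(t^5)-\eta t^6}\le\alpha .
\]
If $W_v>\theta$, then all later vertices in $B_R(v)$ are skipped, so $W_v$ stays constant. If $W_v\le\theta$, then the turn of a vertex $u$ affects only the terms of $W_v$ with $u\in D_A$. If these change, then their new sum is at most $W_u(\pi')\le\alpha$ by Proposition~\ref{prop:split}. So the new value of $W_v$ is at most $\theta+\alpha\le2\theta$.
\end{proof}

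\begin{proof}[Proof of Theorem~\ref{thm:correct}]
Each $D_A$ has at most $k$ vertices, and each vertex lies in at most $N_1$ of these sets. This gives the degree bound. Put $x_A=4\pi^\infty(T_A)$. By Lemma~\ref{lem:invariant},
\[
\sum_{A':\,D_{A'}\cap D_A\ne\emptyset}x_{A'}\le4k\cdot2\theta=\frac12 .
\]
Therefore $x_A\prod_{A'}(1-x_{A'})\ge2\pi^\infty(T_A)$, where the product is over the neighbours of $A$. Theorem~\ref{thm:heaps} now gives slack $1$.

A solution $\omega$ has positive probability under $\pi^\infty$, so it also avoids every $T_A$ with $\pi^\infty(T_A)=0$. Every long pyramid has a net, so none occurs in $\omega$. Lemma~\ref{lem:replay} completes the proof.
\end{proof}

\section{Efficiency of the Algorithm}\label{sec:efficiency}

Steps 1, 2 and 4 of Algorithm~\ref{alg:main} take $O(\log^*n)$ rounds. The cost of Step 3 is governed by the following theorem, which we prove in this section.

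\begin{theorem}\label{thm:shatter}
With probability at least $1-n^{-2}$, every connected component of the residual CSP has at most $(\log n)^{O_{\Delta,\eps}(1)}$ constraints.
\end{theorem}

\subsection{A tail bound for clusters}\label{sec:tail}
We first state a general tail bound, which will be used twice. It has an integer parameter $\Lambda$ with $J\le\Lambda\le2t^{11/2}$. Put
\[
C_0=\lceil4(1+\ln\Delta)/\eta\rceil,\qquad L_j=(8C_0)^j\Lambda\quad(j=1,2,3).
\]
Note that $L_3=o(K)$ as $t\to\infty$.

\begin{definition}[piece]\label{def:piece}
A \emph{piece} $f$ is a heap in which some nodes are declared \emph{wild} and the others \emph{tame}, such that:
\begin{itemize}
\item $|f|\le\Delta K$, and $\lab(f)$ is connected in $G$;
\item at most $w=2\Delta t^2+1$ nodes are wild, and at most $w$ nodes are maximal.
\end{itemize}
A piece \emph{occurs} if all its tame nodes are violated. For a piece, $p(f)$ denotes the product of the violation probabilities over the tame nodes only.
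\end{definition}

The event that $f$ occurs has probability $p(f)$ under $\PP$. It is determined by the columns in $B_1(\lab(f))$.

\begin{definition}[scene and cluster]\label{def:scene}
A \emph{scene} consists of two vertex sets $X$ and $F$, a table $\omega^\infty$, and a table $\omega^u$ for each $u\in F$. We require that in each $\omega^u$, $u\in F$, some long pyramid with a label within distance $\Lambda$ of $u$ occurs.

Put $I=B_R(X)\cup F$. A long pyramid is \emph{alive} if each of its nodes whose label is at distance at least $2$ from $I$ is violated in $\omega^\infty$. Two alive pyramids are \emph{linked} if their label sets are within distance $\Lambda$. The \emph{cluster} $\Cl(z)$ is the union of the label sets of all alive pyramids that can be reached by links from an alive pyramid having $z$ as a label.
\end{definition}

\begin{definition}[objects]\label{def:object}
There are two types of \emph{objects}.
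\begin{itemize}
\item A \emph{thin object} is a pair $(f,u)$, where $f$ is a piece with $|f|\ge C_0\Lambda$ and $u\in B_\Lambda(\lab(f))\cup\{\infty\}$. Its \emph{support} is $B_1(\lab(f))$, and its \emph{weight} is $\e^\Lambda p(f)$. It is \emph{present} in a scene if $u\in F\cup\{\infty\}$ and $f$ occurs in $\omega^u$.
\item A \emph{centre} is a vertex $v$. Its support is $B_R(v)$, and its weight is $2\e^{-K^2}$. It is present if $v\in X$.
\end{itemize}
We write $\wt(o)$ for the weight of an object $o$. A random scene is \emph{sparse} if, for every family of objects with pairwise disjoint supports, the probability that all are present is at most the product of their weights.
\end{definition}

\begin{proposition}\label{prop:tail}
Let $\Gamma=\Delta^{7R}$. For a sparse random scene, a vertex $z$ and an integer $s\ge1$,
\[
\Pr\left[|\Cl(z)|>s^\Gamma\Delta^{3R+L_2}\right]\le2^{1-s}.
\]
If $X$ is always empty, then moreover $\Pr\left[|\Cl(z)|>s\Delta K\Delta^{L_2}\right]\le2^{1-s}$.
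\end{proposition}

The proof is deferred to Section~\ref{sec:witness}.

\subsection{Explaining a $\star$}
The load is an expected number of events. To use it, we must convert it into the probability of a single event. For a table, let $\nu_u$ be the number of nets $A$ such that $u\in D_A$ and $T_A$ holds. Then $W_u(\pi)=\EE_\pi[\nu_u]$, and $\nu_u\le N_1$. Moreover, $\nu_u$ is determined by the columns in $B_R(u)$.

\begin{lemma}\label{lem:mult}
There is an $N_0=\e^{O(t^5)}$ such that the event $H_u=\{\nu_u>N_0\}$ satisfies $\PP[H_u]\le\e^{-2K^2}$ for every $u$.
\end{lemma}

\begin{proof}
Take $\Lambda=J$, $X=F=\emptyset$ and $\omega^\infty\sim\PP$. This scene is sparse, because the columns are independent. Its alive pyramids are the long pyramids that occur.

Apply the second bound of Proposition~\ref{prop:tail} with $s=4K^2$. Except with probability $\Delta^{\rho+1}2^{1-4K^2}\le\e^{-2K^2}$, we have $|\Cl(z)|\le\e^{O(t^4)}$ for all $z\in B_{\rho+1}(u)$. A net counted by $\nu_u$ contains such a $z$, and is a subset of $\Cl(z)$ of size at most $m$. Hence $\nu_u\le\Delta^{\rho+1}(\e^{O(t^4)})^m=\e^{O(t^5)}$.
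\end{proof}

Let $Y_u$ be the event that some long pyramid with a label within distance $\rho+1$ of $u$ occurs. Since $\nu_u\ge1$ implies $Y_u$, every state satisfies $W_u(\pi)\le N_0\pi(Y_u)+N_1\pi(H_u)$. Put $\beta=\alpha/(2N_0)=\e^{-O(t^5)}$. By Proposition~\ref{prop:split}, every vertex $u$ marked with $\star$ satisfies
\begin{equation}\label{eq:dichotomy}
\pi^{i(u)}(Y_u)\ge\beta\qquad\text{or}\qquad\pi^{i(u)}(H_u)\ge\frac{\alpha}{2N_1}.
\end{equation}

\subsection{Explaining a skipped vertex}
The next lemma is an exponential martingale bound in the manner of Freedman \cite{Fre75}.

\begin{lemma}\label{lem:alarm}
For each vertex $v$ there is a nonnegative supermartingale $(\Psi_v^i)$ with $\Psi_v^0\le2\e^{-K^2}$ that changes only at turns of vertices in $B_R(v)$. Its final value satisfies $\Psi_v^\infty\ge1$ if $W_v$ ever exceeds $\theta$, and also if $\pi^{i(v)}(H_v)\ge\alpha/(2N_1)$.
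\end{lemma}

\begin{proof}
Let $r_A^i\le k$ be the number of vertices in $D_A$ whose turn comes after the $i$-th turn. Define
\[
M^i=\sum_{A:\,v\in D_A}\pi^i(T_A)\left(1+\frac{r_A^i}{k}\right),\qquad\kappa=\frac1{4k\alpha}.
\]
Then $W_v(\pi^i)\le M^i\le2W_v(\pi^i)$. We show that $\e^{\kappa M^i}$ is a supermartingale.

Condition on the first $i-1$ turns, and let $u$ take the $i$-th turn. With both sums over the nets $A$ such that $u,v\in D_A$, put
\[
y=\sum_A\pi^{i-1}(T_A),\qquad \xi=\sum_A\pi^{i}(T_A)\left(1+\frac{r_A^i}{k}\right).
\]
By Proposition~\ref{prop:split}, $M^i-M^{i-1}=\xi-\EE\xi-y/k$ and $\EE\xi\le2y$. If the turn leaves the state unchanged with certainty, then $\xi=\EE\xi$, and $M^i\le M^{i-1}$. Otherwise $0\le\xi\le2\alpha$, so $\EE\xi^2\le4\alpha y$ and $\kappa|\xi-\EE\xi|\le1$. Since $\e^x\le1+x+x^2$ for $|x|\le1$,
\[
\EE\,\e^{\kappa(\xi-\EE\xi)}\le1+4\kappa^2\alpha y=1+\kappa y/k\le\e^{\kappa y/k}.
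\]
This proves the supermartingale property. Now set
\[
\Psi_v^i=\e^{\kappa(M^i-\theta)}+\frac{2N_1}{\alpha}\,\pi^{\min\{i,\,i(v)\}}(H_v).
\]
We have $\kappa\theta=2K^2$, and $\kappa M^0\le2\kappa\alpha\le1/2$ by Lemma~\ref{lem:invariant}. So the first term starts below $\e^{-K^2}$. By Lemma~\ref{lem:mult}, the second term starts below $\e^{O(t^7)-2t^{12}}\le\e^{-K^2}$. If $W_v$ ever exceeds $\theta$, then it stays above $\theta$, and the first term ends above $1$. The remaining claims are immediate.
\end{proof}

\subsection{Shattering}

\begin{proof}[Proof of Theorem~\ref{thm:shatter}]
Take $\Lambda=\lceil t^{11/2}\rceil$, so that $\Lambda\ge2\rho+2$ and $1/\beta\le\e^\Lambda$. Run Step 2 and define
\[
X=\{v:\Psi_v^\infty\ge1\},\qquad
F=\{u:\ u\text{ is marked with }\star\text{ and }\pi^{i(u)}(Y_u)\ge\beta\}.
\]
Given the run, draw $\omega^\infty$ from $\pi^\infty$. For each $u\in F$, independently draw $\omega^u$ from $\pi^{i(u)}$ conditioned on $Y_u$. This is a scene. The tables serve only for the analysis.

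\emph{The scene is sparse.}
Fix a family of objects with pairwise disjoint supports. Write $\pi(f)$ for the probability that $f$ occurs, and put $i(\infty)=\infty$. Pieces with disjoint supports occur independently in every state. For $u\in F$, conditioning on $Y_u$ multiplies probabilities by at most $1/\beta$. Given the run, the probability that all the objects are present is therefore at most
\[
\prod_{\text{centres }v}\Psi_v^\infty\ \prod_{\text{thin }(f,u)}\beta^{-1}\pi^{i(u)}(f).
\]
Each factor is the final value of a nonnegative supermartingale, namely $\Psi_v^i$ or $\beta^{-1}\pi^{\min\{i,\,i(u)\}}(f)$. Each of these changes only at turns of vertices in the support of its object. At most one factor changes in any turn, so the product is a supermartingale. Its expectation is at most its initial value, which is at most the product of the weights.

\emph{Components lie in clusters.}
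By Lemma~\ref{lem:alarm}, every skipped vertex lies in $B_R(X)$. By \eqref{eq:dichotomy}, every vertex marked with $\star$ lies in $F\cup X$. So every vertex outside $I$ is assigned.

If $\pi^\infty(T_A)>0$, then some long pyramid $\gamma_A$ with net $A$ occurs with positive probability under $\pi^\infty$. Its nodes with labels at distance at least $2$ from $I$ read only assigned columns, so they are violated in $\omega^\infty$. Thus $\gamma_A$ is alive. If $D_A\cap D_{A'}\ne\emptyset$, then $\dist(A,A')\le2\rho+2\le\Lambda$, so $\gamma_A$ and $\gamma_{A'}$ are linked. Consequently all nets in a component of the residual CSP are subsets of one cluster $\Cl(z)$, and there are at most $N_1|\Cl(z)|$ of them.

Apply Proposition~\ref{prop:tail} with $s=\lceil3\log_2n\rceil+1$, and take a union bound over $z$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
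The colourings in Steps 1 and 4 take $O(\log^*n)$ rounds \cite{Lin92}. The rest of Steps 2 and 4 takes $O(1)$ rounds.

In Step 3, each residual constraint is simulated by a vertex of its net. Every vertex simulates $O(1)$ constraints, and adjacent residual constraints are at distance $O(1)$ in $G$. By Theorems~\ref{thm:correct} and~\ref{thm:shatter}, Lemma~\ref{lem:det} applies with $N=(\log n)^{O_{\Delta,\eps}(1)}$, with probability at least $1-n^{-2}$. It takes $O_{\Delta,\eps}((\log\log n)^{c_0})$ rounds. The output is satisfying by Theorem~\ref{thm:correct}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
This is the speed-up argument of \cite{CP19}. Let $n_0$ be a large constant, let $\tau$ be the running time in Theorem~\ref{thm:main} for $n=n_0$, and put $r=\tau+2$. Since $r=o(\log n_0)$, we can arrange that $\Delta^{r}\le n_0$ and $2/n_0\le\Delta^{-2rb}$.

Give each vertex an independent seed. The seed consists of a uniform identifier in $\{1,\dots,n_0^3\}$ and the randomness for the turn of the vertex. Only finitely many laws can arise at a turn, so the seed can be taken from a finite set. Run the algorithm for $\tau$ rounds with the parameter $n_0$.

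The CSP $\Phi'$ has the seeds as its variables. For each $c$, it requires that the identifiers in $B_r(c)$ are distinct and that the output satisfies $c$. This depends only on the seeds in $B_r(c)$, so the constraint degree is at most $\Delta^{2r}$.

The identifiers in $B_r(c)$ collide with probability at most $1/n_0$. If they are distinct, then the output on $\vbl(c)$ is the same as in a run on the subfamily $B_r(c)$. That subfamily has at most $n_0$ constraints and satisfies Condition~\ref{cond:slack}. Hence $p'\le2/n_0\le\Delta^{-2rb}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lca}]
Brandt, Grunau and Rozho\v{n} \cite{BGR21} proved that, for some constant $b$, instances of bounded degree with $p'(\Delta')^b\le1$ have a local computation algorithm with $O(\log n)$ probes. Apply it to $\Phi'$. A query to $\Phi$ needs $O(1)$ queries to $\Phi'$, and a probe into $\Phi'$ needs $O(1)$ probes into $\Phi$.
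\end{proof}

For Theorem~\ref{thm:measurable} we use the following special case of Bernshteyn's transfer theorem.

\begin{theorem}[{\cite[Theorem 2.14]{Ber23}}]\label{thm:transfer}
Let $\Pi$ be a labelling problem with finitely many labels that can be checked within a constant radius. Let $\mathcal G$ be a class of finite labelled graphs of bounded degree that is closed under adding isolated vertices. Suppose that a randomized LOCAL algorithm solves $\Pi$ on the $n$-vertex members of $\mathcal G$ in $o(\log n)$ rounds, with probability at least $1-1/n$. Let $H$ be a Borel labelled graph in which every ball of radius $r$ is isomorphic to a ball of radius $r$ in a member of $\mathcal G$ with $2^{O(r)}$ vertices. Then $\Pi$ has a $\mu$-measurable solution on $H$ for every Borel probability measure $\mu$, and a Baire-measurable solution for every compatible Polish topology.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:measurable}]
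Let $H$ be the incidence graph between variables and constraints. Using a Borel linear order on $V$, label each constraint with its truth table, and each incidence with the position of the variable in the constraint. Only finitely many labels are needed.

Let $\mathcal G$ consist of the labelled incidence graphs of the finite CSPs that obey the same bounds and Condition~\ref{cond:slack}. Every ball of radius $r$ in $H$ is a ball in the incidence graph of a subfamily with $2^{O(r)}$ constraints. Theorem~\ref{thm:main}, run with random identifiers from $\{1,\dots,n^4\}$, supplies the required algorithm. Extend $\mu$ by zero to the constraints, and give $H$ a disjoint union topology. Now apply Theorem~\ref{thm:transfer} and restrict the solution to $V$.
\end{proof}

\section{The Two-Type Witness Tree}\label{sec:witness}

In this section we prove Proposition~\ref{prop:tail}. We show that a large cluster forces a large tree of present objects with disjoint supports, and that such trees have small total weight.

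\begin{definition}[witness tree]
The \emph{footprint} of a thin object $(f,u)$ is $\lab(f)$, and the object \emph{attaches} at a vertex $y$ if $\dist(y,\lab(f))\le|f|/C_0$. The footprint of a centre $v$ is $B_{3R}(v)$, and the centre attaches at $y$ if $\dist(y,v)\le4R$.

A \emph{witness tree} at $z$ is a rooted tree with root $z$, whose footprint is $\{z\}$. Its other elements are objects with pairwise disjoint supports, each of which attaches at some vertex in the footprint of its parent. The tree is \emph{trim} if every centre has at most two children.
\end{definition}

\subsection{Cutting pyramids into pieces}
Let $\gamma$ be a long pyramid, let $S$ be a vertex set, and put $\phi=\dist(\cdot,S)$. Call an integer $\ell$ \emph{thin} if at most $\Delta t^2$ nodes of $\gamma$ have a label with $\phi=\ell$. Since $|\gamma|\le\Delta t^2J$, any $J$ consecutive integers include a thin one.

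\begin{lemma}\label{lem:cut}
Let $\ell$ be thin, and let $\ell'>\ell$ be thin or infinite. Let $y\in\lab(\gamma)$ satisfy $\ell\le\phi(y)\le\ell'$. Let $C$ be the component of $y$ in the subgraph of $G$ induced by $\{c\in\lab(\gamma):\ell\le\phi(c)\le\ell'\}$. Obtain $f$ from $\gamma$ by deleting all nodes with labels outside $C$, and declaring wild the nodes at the finite levels among $\ell,\ell'$. Then:
\begin{enumerate}
\item $f$ is a piece, and each tame node reads the same entries in $f$ as in $\gamma$;
\item either $|f|\ge K$, or $C$ contains a vertex $c$ with $\phi(c)\in\{\ell,\ell'\}$ finite, and then $|f|\ge|\phi(y)-\phi(c)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $2\Delta t^2$ wild nodes. Consider a tame node with label $c$. Since $\phi$ changes by at most one along an edge, every label of $\gamma$ in $N[c]$ belongs to $C$. So all nodes whose labels share a variable with $c$ are kept, in the same order, and the node reads the same entries. For the same reason, a tame node that is maximal in $f$ is the top of $\gamma$. Thus $f$ has at most $w$ maximal nodes.

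If $C=\lab(\gamma)$, then $|f|=|\gamma|\ge K$. Otherwise, since $\lab(\gamma)$ is connected, some $c\in C$ is adjacent to a label outside $C$. This forces $\phi(c)\in\{\ell,\ell'\}$. A path in $C$ from $y$ to $c$ has at least $|\phi(y)-\phi(c)|$ vertices.
\end{proof}

\begin{lemma}\label{lem:piecesum}
For every vertex $z$, the pieces $f$ with $z\in\lab(f)$ satisfy $\sum_fp(f)\,\e^{\eta|f|}\le\e^{J}$.
\end{lemma}

\begin{proof}
Call a node of $f$ \emph{special} if it is wild, maximal, or covered by a wild node in the partial order. A node covers at most $\Delta$ nodes, at most one for each label in its closed neighbourhood. So there are $j\le(\Delta+2)w$ special nodes. List them as $a_1,\dots,a_j$ in an order compatible with the partial order.

Let $h_i$ consist of the nodes at or below $a_i$ that are not at or below any of $a_1,\dots,a_{i-1}$. Then $f$ is the concatenation $h_1\cdots h_j$, and $h_i$ is a pyramid with top $a_i$. If $a_i$ is wild, then $h_i$ is that single node, because the nodes it covers come earlier in the list. Otherwise all nodes of $h_i$ are tame.

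Since $\lab(f)$ is connected, the factors can be reordered so that the first has $z$ as a label, and each later one has a label within distance one of the labels of the preceding ones. There are at most $\Delta^2K$ choices for this label. Given the label, a single wild node contributes $\e^\eta\le2$ to the sum. The tame pyramids with at most $\Delta K$ nodes contribute at most $3\Delta K/\eps$, by Lemma~\ref{lem:pyramids}. The reordered list and the permutation determine $f$. The sum is therefore at most
\[
\sum_{j\le(\Delta+2)w}j!\,\bigl(\Delta^2K(2+3\Delta K/\eps)\bigr)^j=\e^{O(t^2\log t)}\le\e^J.\qedhere
\]
\end{proof}

\subsection{Covering a cluster by a witness tree}

\begin{lemma}\label{lem:cover}
For every scene and every vertex $z$, there is a witness tree at $z$ whose objects are all present, such that $\Cl(z)\subseteq B_{L_2}(S)$, where $S$ is the union of its footprints.
\end{lemma}

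\begin{proof}
Let $X'\subseteq X$ be a maximal subset with pairwise distances greater than $2R$. Start with the root alone. Let $S$ always denote the union of the current footprints. Apply the following rules for as long as possible, giving priority to the first.
\begin{enumerate}
\item If some $v\in X'$ that is not yet in the tree has $\dist(v,S)\le4R$, then add the centre $v$.
\item If some present thin object $(f,u)$ satisfies
\begin{equation}\label{eq:profit}
\delta:=\dist(\lab(f),S)\ge3\qquad\text{and}\qquad|f|\ge C_0(\delta+\Lambda),
\end{equation}
then add it.
\end{enumerate}
The new object attaches at a nearest vertex of $S$, and we choose its parent accordingly. The process stops because $G$ is finite.

The supports are pairwise disjoint. For two centres this follows from the choice of $X'$. A thin object is at distance at least $3$ from all earlier footprints, so its support misses all earlier supports. Finally, suppose that $(f,u)$ is added before a centre $v$. At that time $\dist(v,S)>4R$, by the priority rule. Also $\lab(f)\subseteq B_R(S)$, because $\delta$ and $|f|$ are at most $\Delta K$. So $\dist(v,\lab(f))>3R$, and the two supports are disjoint.

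Now let $S$ be the final set, and put $\phi=\dist(\cdot,S)$. We establish two gaps.

\medskip\noindent\emph{Claim 1: no vertex $u\in I$ has $L_1<\phi(u)\le L_3$.}

First let $u\in B_R(X)$ and $\phi(u)\le L_3\le R$. Then $u$ is within distance $3R$ of some $v\in X'$, and $\dist(v,S)\le4R$. So $v$ is in the tree, and $\phi(u)=0$.

Next let $u\in F$ and $L_1<\phi(u)\le L_3$. A long pyramid $\gamma$ occurs in $\omega^u$ and has a label $y$ within distance $\Lambda$ of $u$. Thus $L_1-\Lambda<\phi(y)\le L_3+\Lambda$. Choose a thin $\ell\in[3,J+2]$, so that $\ell\le2\Lambda<\phi(y)$. Apply Lemma~\ref{lem:cut} with $\ell'=\infty$. The resulting piece $f$ occurs in $\omega^u$, has $y$ as a label, and has $\delta\ge3$. One of the following holds:
\begin{itemize}
\item $|f|\ge K$ and $\delta\le L_3+\Lambda$;
\item $\delta=\ell\le2\Lambda$ and $|f|\ge L_1-3\Lambda\ge3C_0\Lambda$.
\end{itemize}
In both cases \eqref{eq:profit} holds; in the first we use $L_3=o(K)$. So $(f,u)$ is a present thin object that could still be added, a contradiction.

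\medskip\noindent\emph{Claim 2: no alive pyramid has a label $y$ with $L_2<\phi(y)\le L_2+\Lambda$.}

Suppose that $\gamma$ is alive and has such a label. Choose thin integers
\[
\ell\in[L_1+2,\,L_1+J+1]\qquad\text{and}\qquad\ell'\in[L_3-J-1,\,L_3-2],
\]
and apply Lemma~\ref{lem:cut}. By Claim 1, all labels of the resulting piece $f$ are at distance at least $2$ from $I$. So $f$ occurs in $\omega^\infty$. We have $3\le\delta\le L_2+\Lambda$, and one of the following holds:
\begin{itemize}
\item $|f|\ge K$;
\item $f$ reaches level $\ell$, so $\delta\le L_1+2\Lambda$ and $|f|\ge L_2-L_1-2\Lambda\ge C_0(L_1+3\Lambda)$;
\item $f$ reaches level $\ell'$, so $|f|\ge L_3-L_2-3\Lambda\ge C_0(L_2+2\Lambda)$.
\end{itemize}
In each case \eqref{eq:profit} holds, and $(f,\infty)$ could still be added. This proves the claim.

\medskip
Label sets are connected. By Claim 2, the labels of an alive pyramid therefore lie either all in $\{\phi\le L_2\}$ or all in $\{\phi>L_2+\Lambda\}$. Linked pyramids lie on the same side. Since $\phi(z)=0$, the lemma follows.
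\end{proof}

\subsection{Counting witness trees}
The footprint of a centre is so large that we cannot sum over all sets of its children. This is the reason for trimming.

\begin{lemma}\label{lem:count}
For every $z$, the trim witness trees $\mathcal T$ at $z$ satisfy $\sum_{\mathcal T}\prod_{o\in\mathcal T}2\wt(o)\le2$, where the product is over the objects of $\mathcal T$.
\end{lemma}

\begin{proof}
Fix a vertex $y$. A piece with $j$ nodes that attaches at $y$ has a label in a ball with at most $\Delta^{j/C_0}$ vertices. It gives rise to at most $2j\Delta^\Lambda$ thin objects. We have $J\le\Lambda\le j/C_0$, and $(\e\Delta)^{2/C_0}\le\e^{\eta/2}$ by the choice of $C_0$. By Lemma~\ref{lem:piecesum}, the thin objects that attach at $y$ have total weight at most
\[
\sum_{j\ge C_0\Lambda}\Delta^{j/C_0}\cdot2j\Delta^\Lambda\cdot\e^\Lambda\cdot\e^{J-\eta j}
\le\sum_{j\ge J}2j\,\e^{-\eta j/2}=\e^{-\Omega(J)}.
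\]
The centres that attach at $y$ have total weight at most $2\Delta^{4R}\e^{-K^2}$.

Now drop the requirement of disjoint supports between an object and its descendants, and between different subtrees. Let $\Sigma_d$ be the maximum over $y$ of the sum of $\prod2\wt(o)$ over the trim trees of objects with at most $d$ levels whose first object attaches at $y$. Here the subtrees of each object form a set. We have $\Sigma_0=0$. Suppose that $\Sigma_d\le1/(\Delta K)$.

A thin object has a footprint of at most $\Delta K$ vertices, so its sets of subtrees contribute at most $\exp(\Delta K\Sigma_d)\le\e$. A centre has at most two subtrees, which contribute at most $(1+\Delta^{3R})^2$. Therefore
\[
\Sigma_{d+1}\le2\e\cdot\e^{-\Omega(J)}+4\Delta^{4R}(1+\Delta^{3R})^2\e^{-K^2}\le\frac1{\Delta K}.
\]
So this bound holds for all $d$. The sets of subtrees of the root contribute at most $\exp(1/(\Delta K))\le2$.
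\end{proof}

\begin{lemma}\label{lem:trim}
Let $\mathcal T$ be a witness tree in which every trim subtree containing the root has at most $s$ elements. Then $\mathcal T$ has at most $s^\Gamma$ elements.
\end{lemma}

\begin{proof}
The supports of the children of an element are disjoint, and they all meet the $4R$-neighbourhood of its footprint. So an element has at most $\Delta^{3R}\Delta^{4R}=\Gamma$ children.

For an element $o$, let $b(o)$ be the largest size of a trim subtree with top element $o$. We show by induction from the leaves that the full subtree of $o$ has at most $b(o)^\Gamma$ elements. Let $b_1\ge b_2\ge\cdots$ be the values of $b$ at the children of $o$, padded with zeros. Then $b(o)\ge1+b_1+b_2$. The full subtree has size at most
\[
1+b_1^\Gamma+(\Gamma-1)b_2^\Gamma\le1+(b_1+b_2)^\Gamma\le b(o)^\Gamma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
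By sparsity and Lemma~\ref{lem:count}, the probability that some trim witness tree at $z$ has at least $s$ objects, all of them present, is at most $2^{1-s}$. Suppose that there is no such tree.

By Lemma~\ref{lem:trim}, the tree of Lemma~\ref{lem:cover} has at most $s^\Gamma$ elements. Each footprint has at most $\Delta^{3R}$ vertices, which gives the first bound. If $X=\emptyset$, then this tree has no centres and is itself trim. It then has at most $s$ elements, each with a footprint of at most $\Delta K$ vertices, which gives the second bound.
\end{proof}

\section{Conclusion and Open Problems}
On graphs of bounded degree, the Lov\'asz local lemma can be solved in $\poly(\log\log n)$ rounds up to Shearer's bound, with any fixed slack. The polynomial conditions in earlier work on distributed algorithms, local computation and measurable solutions are thus unnecessary. Several questions remain.
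\begin{itemize}
\item The conjecture of Chang and Pettie, that $O(\log\log n)$ rounds suffice, is still open. By Theorem~\ref{thm:reduction}, it can be studied under whichever condition is more convenient.
\item Our constants grow very quickly with $\Delta$ and $1/\eps$. Is there an algorithm with $\poly(\Delta,1/\eps)\cdot\poly(\log\log n)$ rounds?
\item Our table consists of independent variables. Does the result extend to the lopsided local lemma, for instance on random permutations?
\end{itemize}

\appendix

\section{A Deterministic Solver for Small Components}\label{sec:det}

The following lemma is a standard derandomization \cite{GHK18,RG20}. We include a proof under Condition~\ref{cond:slack}. It uses two known deterministic algorithms.
\begin{itemize}
\item A graph of maximum degree $d$, with identifiers of $O(\log n)$ bits, can be coloured with $O(d^2)$ colours in $O(\log^*n)$ rounds \cite{Lin92}.
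\item A graph with at most $N$ vertices, with identifiers of $O(\log N)$ bits, can be partitioned in $\poly(\log N)$ rounds into parts of weak diameter $\poly(\log N)$. The parts receive $O(\log N)$ colours, and different parts of the same colour are non-adjacent \cite{RG20}.
\end{itemize}

\begin{lemma}\label{lem:det}
Fix $\Delta$ and $\eps$. There is a deterministic LOCAL algorithm that, given $N$, solves every CSP of constraint degree at most $\Delta$ that satisfies Condition~\ref{cond:slack} and whose components have at most $N$ constraints. With identifiers of $O(\log n)$ bits, it takes $O_{\Delta,\eps}((\log N)^{c_1}\log^*n)$ rounds, where $c_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Consider one component, and suppose first that its identifiers have $O(\log N)$ bits. Choose $L=O(\log N)$ with $(3N/\eps)\e^{-\eta L}<1$, and take a table of height $\Delta L$. By Lemma~\ref{lem:pyramids}, the expected number of occurring pyramids with between $L$ and $\Delta L$ nodes is less than $1$.

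Each such pyramid reads columns in a set of diameter at most $r=\Delta L+2$. Partition the power graph $G^r$ as above, and go through the colours in order. Each part of the current colour fixes its columns so that the conditional expectation of the number of occurring pyramids does not increase. The parts can do this simultaneously, because no pyramid reads from two parts of the same colour. In the end, none of these pyramids occurs. By Lemma~\ref{lem:replay}, $\Replay(\omega,L)$ returns a satisfying assignment. All this takes $\tau=\poly(\log N)$ rounds.

For long identifiers, first colour $G^{2\tau+4}$ with $O(N^2)$ colours, in $O(\tau\log^*n)$ rounds. Then use the colours as identifiers. The colours in any ball $B_{\tau+2}(c)$ are distinct, and they extend to distinct identifiers on the whole component. So the output on $\vbl(c)$ agrees with that of a valid run, and it satisfies $c$.
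\end{proof}

\end{document}
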